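\documentclass[11pt,a4paper,leqno]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm,mathrsfs,enumitem,hyperref}
\setlist[enumerate,1]{label=(\alph*),ref=(\alph*)}
\swapnumbers
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{setup}[theorem]{}
\newcommand{\R}{\mathbf R}
\newcommand{\Z}{\mathbf Z}
\newcommand{\C}{\mathbf C}
\newcommand{\HM}{\mathscr H}
\newcommand{\LM}{\mathscr L}
\newcommand{\EE}{\mathbf E}
\newcommand{\XX}{\mathcal X}
\newcommand{\ZZ}{\mathcal Z}
\newcommand{\area}{|\cdot|}
\newcommand{\without}{\sim}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Lip}{Lip}

\title{Convexity, ellipticity, and the coefficient group\\ in the anisotropic Plateau problem}
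\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that solvability of the anisotropic Plateau problem for sets depends on the coefficient group. Given $m\ge2$ and any finite set of primes, we construct a smooth uniformly convex integrand on $m$-planes in some $\R^n$ which is elliptic modulo $p$ exactly when $p$ is outside that set. For these $p$ the Plateau problem is always solvable. For the remaining $p$ it has no solution even when the boundary is a round sphere; if $m=2$, this requires a smooth weight. We also prove that neither of convexity and Almgren's ellipticity implies the other whenever $2\le m\le n-2$. This answers a question of Fang and Kolasi\'nski and shows that neither condition implies the atomic condition in any of these dimensions.
\end{abstract}

\tableofcontents

\section{Introduction}

In Reifenberg's formulation~\cite{Rei60} of the Plateau problem one fixes a boundary $B\subseteq\R^n$, an abelian group $G$, and a homology class of $B$ with coefficients in $G$. The competitors are the compact $m$ dimensional sets in which this class dies. Almgren~\cite{Alm68} replaced their area by the integral $\Phi_F$ of a function $F$ of the tangent plane. He obtained existence and almost everywhere regularity of minimisers provided $F$ is \emph{elliptic with respect to $G$}, which means that flat discs solve their own Plateau problems with a margin. Later~\cite{Alm76} he used a condition which is equivalent to ellipticity with respect to all groups at once. Conditions of this type underlie the existence theorems of Harrison and Pugh~\cite{HP17}, of De~Philippis, De~Rosa, and Ghiraldin~\cite{DDG20}, and of Fang and Kolasi\'nski~\cite{FK18}.

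These theorems leave open which integrands they apply to. For currents it suffices that $F$ come from a uniformly convex norm on $m$-vectors; see~\cite[5.1.2]{Fed69}. Fang and Kolasi\'nski~\cite[3.19]{FK18} asked whether convexity suffices for sets. One may also ask whether convexity is necessary, and whether the group in Almgren's hypothesis matters. For the area integrand the group changes the minimiser, but a minimiser exists for every finite group.

In this article we answer these three questions. The main theorem~\ref{thm:main} says that \emph{every} finite set of primes is the set of those $p$ for which some smooth uniformly convex integrand fails to be elliptic with respect to $\Z/p$. At these primes existence fails too. Already in $\R^4$ no two primes give the same notion of ellipticity. In~\ref{thm:convex} we exhibit a norm, induced by a scalar product on $m$-vectors, which is elliptic for no group, and an integrand which is elliptic for all groups but is not convex. Both exist whenever $2\le m\le n-2$. The second comes from~\ref{thm:extension}: on any bounded set of matrices, every quasiconvex function agrees up to a constant with an integrand for which flat discs are minimising among sets.

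Earlier results relating convexity to ellipticity concern oriented competitors counted with multiplicity. Burago and Ivanov~\cite{BI04} proved that minimality of discs among real chains is equivalent to convexity, and that minimality among integral chains is strictly weaker. De~Rosa, Lei, and Young~\cite{DLY25} characterised polyconvexity by means of multivalued graphs, and Le\'sniak~\cite{Les26} treated the uniform versions. A set, however, need not be orientable, and it pays only once for a sheet of high multiplicity. Our examples use both facts.

De~Philippis, De~Rosa, and Ghiraldin~\cite{DDG18} introduced the \emph{atomic condition} and asked how it relates to ellipticity and convexity. It implies strict ellipticity, by De~Rosa and Kolasi\'nski~\cite{DK20}, and strict convexity, by~\cite{DLY25}. Jakimiuk, Kolasi\'nski, and Le\'sniak~\cite{JKL26} showed that strict convexity does not imply it if $2\le m\le n-3$. In section~\ref{sec:ac} we conclude that both converses fail for all $2\le m\le n-2$.

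To disprove ellipticity one needs a single competitor. For~\ref{thm:convex}\ref{i:cv:a} we use a known Lagrangian M\"obius band; see Qiu~\cite{Qiu01} and Goldstein~\cite{Gol04}. The real difficulty is to prove ellipticity modulo one prime when it fails modulo another. Calibrations are not available, and the usual lower bounds by projections do not see the group. We count points in the fibres of several projections at once. Our integrand forces each of $k+1$ projections to be almost injective on an efficient competitor. A Lipschitz approximation argument then shows that a typical fibre of one further projection has either $1$ or $k+1$ points, each carrying the coefficient $g$ of the boundary. The second alternative is possible only if $kg=0$.

\section{Notation}

Our conventions are mostly those of~\cite{Fed69}. We write $A\without B$ for the difference of sets, $f[A]$ for the image, $\mathbf B(a,r)$ for the closed ball, and $t_+=\max\{t,0\}$. An oriented $m$-plane and its unit simple $m$-vector are denoted by the same letter. For a linear map $X=(X^1,\dots,X^m):\R^n\to\R^m$ and $P\in\bigwedge_m\R^n$ we set
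\[
 J_X(P)=\langle P,X^1\wedge\dots\wedge X^m\rangle .
\]
A \emph{disc} is a closed round ball in an oriented affine $m$-plane. The relative boundary of a disc or a convex polytope $D$ is $\partial D$, and $[\partial D]$ is its fundamental class.

Throughout, $m\ge2$, $G$ is an abelian group, and $g\in G\without\{0\}$. Homology is \v Cech homology. Polyhedral chains have coefficients in $G$. The letter $\Gamma$ stands for constants which may change from line to line.

\section{Statement of the main results}

\begin{definition}
An \emph{integrand} is a continuous function $F\ge0$ on the cone of simple $m$-vectors in $\R^n$ such that $F(tP)=|t|F(P)$ for $t\in\R$. The area integrand is $\area$. We call $F$
\begin{itemize}
\item \emph{smooth} if it is positive and of class $\mathscr C^\infty$ on the Grassmannian;
\item \emph{convex} if it is the restriction of a seminorm on $\bigwedge_m\R^n$ (this is also called \emph{polyconvex});
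\item \emph{uniformly convex} if $F-c\area$ is convex for some $c>0$.
\end{itemize}
A \emph{weight} is a function $w\in\mathscr C^\infty(\R^n,\R)$ lying between two positive constants.
\end{definition}

\begin{definition}
A \emph{surface} is a compact $(\HM^m,m)$ rectifiable subset of $\R^n$. For a Borel $(\HM^m,m)$ rectifiable set $S$ with approximate tangent planes $T_xS$ we put
\[
 \Phi_{wF}(S)=\int_S w(x)F(T_xS)\,d\HM^m(x) ,
\]
and we omit $w$ if $w=1$. If $B$ is compact, a surface $S$ \emph{spans} $\sigma\in\check{\mathbf H}_{m-1}(B;G)$ if $\sigma$ is mapped to zero in $\check{\mathbf H}_{m-1}(B\cup S;G)$.
\end{definition}

\begin{definition}[cf.~{\cite[1.2]{Alm68}} and~{\cite[IV.1(7)]{Alm76}}]
Consider, for a disc $D$ and a surface $S$, the inequality
\begin{equation}\label{eq:ell}
 \Phi_F(S)-\Phi_F(D)\ge c\bigl(\HM^m(S)-\HM^m(D)\bigr).
\end{equation}
The integrand $F$ is called
\begin{itemize}
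\item \emph{$g$-semi-elliptic} if \eqref{eq:ell} holds with $c=0$ whenever $S$ spans $g[\partial D]$;
\item \emph{elliptic with respect to $G$} if for some $c>0$ it holds whenever $S$ spans $g[\partial D]$ for some $g\in G\without\{0\}$;
\item \emph{elliptic} if for some $c>0$ it holds whenever no Lipschitz map $\R^n\to\R^n$ fixing $\partial D$ takes $S$ into $\partial D$.
\end{itemize}
\end{definition}

\begin{remark}\label{rem:hopf}
A surface spanning $g[\partial D]$ cannot be retracted onto $\partial D$, so an elliptic integrand is elliptic with respect to every group. Conversely, suppose $S$ spans $g[\partial D]$ for no non-zero $g\in\R/\Z$. The set $S\cup\partial D$ has topological dimension at most $m$, so Hopf's extension theorem gives a continuous retraction onto $\partial D$; see~\cite[Chapters VII, VIII]{HW41}. Approximating it and projecting back onto $\partial D$, we make it Lipschitz. Hence, $F$ is elliptic if and only if it is elliptic with respect to $\R/\Z$. By~\cite[Corollary 5.13]{DK20} this is also the notion used in~\cite[3.16]{FK18}, where $S$ may be unrectifiable.
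\end{remark}

The next theorem is quoted only to obtain~\ref{thm:main}\ref{i:m:b}.

\begin{theorem}[Almgren~{\cite[1.4]{Alm68}}]\label{thm:almgren}
Let $G$ be finite, $F$ a smooth integrand elliptic with respect to $G$, $w$ a weight, $B\subseteq\R^n$ a compact smooth $m-1$ dimensional submanifold, and $\sigma\in\check{\mathbf H}_{m-1}(B;G)$. Then $\Phi_{wF}$ attains its infimum among the surfaces spanning $\sigma$.
\end{theorem}

For an $m$-plane $T$ we define the weight $w_T$ by
\[
 w_T=1\quad\text{if } m\ge3,\qquad w_T(x)=2-\exp(-\dist(x,T)^2)\quad\text{if } m=2 .
\]
We can now state our results.

\begin{theorem}\label{thm:main}
Let $m\ge2$ and let $\Pi$ be a finite set of primes. For every sufficiently large $n$ there exist a smooth uniformly convex integrand $F$ on $m$-planes in $\R^n$ and an $m$-plane $T$, with unit disc $D$, such that the following holds.
\begin{enumerate}
\item\label{i:m:a} $F$ is elliptic with respect to an abelian group $G$ if and only if $G$ has no element whose order belongs to $\Pi$.
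\item\label{i:m:b} If $p\notin\Pi$ is a prime, then for every weight $w$, every compact smooth $m-1$ dimensional submanifold $B$, and every $\sigma\in\check{\mathbf H}_{m-1}(B;\Z/p)$, the functional $\Phi_{wF}$ has a minimiser among the surfaces spanning $\sigma$.
\item\label{i:m:c} If $p\in\Pi$, then $\Phi_{w_TF}$ has no minimiser among the surfaces spanning $[\partial D]\in\check{\mathbf H}_{m-1}(\partial D;\Z/p)$.
\end{enumerate}
If $\Pi$ consists of all primes up to some bound, then any $n\ge m+2$ may be used.
\end{theorem}

\begin{theorem}\label{thm:convex}
Let $2\le m\le n-2$.
\begin{enumerate}
\item\label{i:cv:a} Let $T=e_1\wedge e_2\wedge e_5\wedge\dots\wedge e_{m+2}$, let $D$ be its unit disc, and set
\[
 \Omega=(dx_1\wedge dx_2+dx_3\wedge dx_4)\wedge dx_5\wedge\dots\wedge dx_{m+2},\qquad
 F(P)=\bigl(|P|^2+49\langle P,\Omega\rangle^2\bigr)^{1/2}.
\]
Then $F$ is smooth and uniformly convex. For every $G$ and every $g\in G\without\{0\}$ it fails to be $g$-semi-elliptic, and $\Phi_{w_TF}$ has no minimiser among the surfaces spanning $g[\partial D]$.
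\item\label{i:cv:b} There exists a smooth elliptic integrand which is not convex.
\end{enumerate}
\end{theorem}

\begin{remark}
The bound $n\ge m+2$ in~\ref{thm:main} and~\ref{thm:convex}\ref{i:cv:a} is optimal. If $n=m+1$, then every $m$-covector is simple, so a convex integrand is a supremum of functions $|J_X|$ and is $g$-semi-elliptic by~\ref{rem:degree}.

Some questions remain. For general $\Pi$ our dimension $n$ grows with $\Pi$. We do not know whether the weight is needed when $m=2$. We also do not decide whether ellipticity with respect to some $\Z/p$ implies ellipticity with respect to $\Z$.
\end{remark}

\section{Reduction to polyhedral chains}

Our counting arguments need a coefficient on each sheet of a competitor. We therefore show that it is enough to test semi-ellipticity on supports of polyhedral chains.

\begin{definition}
A \emph{test pair} $(C,Q)$ for $g$ consists of an oriented $m$ dimensional convex polytope $Q$ and a polyhedral $m$-chain $C$ with $\partial C=g\,\partial Q$. For an $m$-plane $T$ we set
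\[
 \mu(F,T,g)=\inf\bigl\{\Phi_F(\spt C)/\HM^m(Q): (C,Q)\text{ is a test pair for $g$ with $Q$ parallel to }T\bigr\},
\]
and we put $\mu(F,tT,g)=|t|\mu(F,T,g)$ for $t\in\R$.
\end{definition}

Finer approximations than the following one were constructed by Feuvrier~\cite{Feu12}.

\begin{lemma}\label{lem:poly}
Let $F$ be an integrand, $Q$ an $m$-cube, $S\supseteq\partial Q$ a surface, and $\varepsilon>0$. There exist a compact polyhedron $R$ of dimension at most $m$ and a continuous map $S\to R$ fixing $\partial Q$ such that $\Phi_F(R)\le\Phi_F(S)+\varepsilon$.
\end{lemma}

\begin{proof}
Here $\Gamma=\Gamma(n)$. Let $W$ be an $m$-cube whose side is a multiple of $d>0$. In orthonormal coordinates adapted to $W$ put $W(t)=W+[-t,t]^n$. Take the standard triangulation of the grid of mesh $d$ containing the vertices of $W$. Send each vertex in $W(d)$ to its nearest point of $W$, fix the other vertices, and extend affinely over simplices. The resulting map is $\Gamma$-Lipschitz, takes $W(d)$ into $W$ and $W(2d)$ into itself, and is the identity outside $W(2d)$.

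Let $1/\delta$ be a large integer. For $\HM^m$ almost all $x\in S$ and all small $r>0$, an $m$-cube $W\subseteq x+T_xS$ with centre $x$ and side $r$ satisfies, with $d=\delta r$,
\begin{gather*}
 W(2d)\cap\partial Q=\varnothing,\qquad \HM^m(S\cap W(2d))\ge r^m,\\
 \HM^m(S\cap W(2d)\without W(d))\le\Gamma\delta r^m,\qquad
 \Phi_F(W)\le\Phi_F(S\cap W(2d))+\delta r^m .
\end{gather*}
By Vitali's theorem finitely many disjoint such boxes $W_i(2d_i)$ cover $S$ up to measure $\delta$. Let $\rho$ be the composition of the corresponding maps, $A=\bigcup W_i$, and $S'=\rho[S]$. Then
\[
 \Phi_F(A)\le\Phi_F(S)+\delta\HM^m(S),\qquad \HM^m(S'\without A)\le\Gamma\delta(1+\HM^m(S)).
\]

Choose a cubical grid which has $\partial Q$ in its $(m-1)$-skeleton and whose mesh is much smaller than all $d_i$. Project $S'$ into the $m$-skeleton by the Federer--Fleming construction; cf.~\cite[4.2.6--9]{Fed69} and~\cite[7.13]{FK18}. The centres of projection can be chosen off the current image of $S'$ and so as to control the image of $S'\without A$. This gives a map $\psi$ which preserves closed cubes, fixes the $m$-skeleton, and satisfies $\HM^m(\psi[S'\without A])\le\Gamma\HM^m(S'\without A)$. In each $m$-face not covered by $\psi[S']$ project radially onto the boundary from an omitted point. Finally apply $\rho$ again.

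The image of $S$ now lies in the polyhedron $R$ formed by $A$ and the images under $\rho$ of the covered $m$-faces and of finitely many $(m-1)$-faces. A covered face either lies in some $W_i(d_i)$, and then $\rho$ takes it into $A$, or is covered by $\psi[S'\without A]$. Thus $\HM^m(R\without A)\le\Gamma\delta(1+\HM^m(S))$, and it remains to take $\delta$ small.
\end{proof}

\begin{lemma}\label{lem:value}
If $D$ is a disc parallel to $T$, then
\[
 \inf\{\Phi_F(S): S\text{ spans }g[\partial D]\}=\mu(F,T,g)\,\HM^m(D).
\]
The infimum is the same among surfaces lying in any given neighbourhood of $D$. In particular, $F$ is $g$-semi-elliptic if and only if $\Phi_F(\spt C)\ge\Phi_F(Q)$ for all test pairs for $g$.
\end{lemma}

\begin{proof}
Given a test pair $(C,Q)$ parallel to $T$, fill the interior of $D$, up to small measure, with finitely many small disjoint homothetic copies of $Q$. Replace their interiors by the corresponding copies of $\spt C$. The result spans $g[\partial D]$ and is close to $D$. This proves ``$\le$''.

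Given $S$ spanning $g[\partial D]$, fill a cube $Q\subseteq T$ in the same way with discs $D_i$ and replace their interiors by copies of $S$. We have $[\partial Q]=\sum[\partial D_i]$ in the perforated cube, so the new surface spans $g[\partial Q]$. So does the polyhedron given by~\ref{lem:poly}, which therefore carries a chain with boundary $g\,\partial Q$. This proves ``$\ge$''.
\end{proof}

\begin{remark}\label{rem:degree}
Let $(C,Q)$ be a test pair and $X:\R^n\to\R^m$ linear with $J_X>0$ on $Q$. If $x$ is interior to a face of $C$ on which $J_X\ne0$, orient the face so that $J_X>0$ and let $\theta_X(x)\in G$ be its coefficient. The chain $X_\#(C-gQ)$ is an $m$-cycle in $\R^m$, so it vanishes. Hence, for almost all $y$ the fibre $\spt C\cap X^{-1}\{y\}$ consists of finitely many such points and
\begin{equation}\label{eq:degree}
 \sum_{x\in\spt C\cap X^{-1}\{y\}}\theta_X(x)=
 \begin{cases} g&\text{if } y\in X[Q],\\ 0&\text{otherwise.}\end{cases}
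\end{equation}
By the area formula $|J_X|$ is $g$-semi-elliptic for every $g$. Semi-ellipticity is preserved by sums, positive multiples, suprema, and rotations; in particular, $\area$ has it. We shall often use the following observation: if $F\ge F'$, and $F'$ is $g$-semi-elliptic, and $F(T)=F'(T)$, then $\mu(F,T,g)=F(T)$.
\end{remark}

\begin{lemma}\label{lem:smooth}
Every integrand $F_0$ is a uniform limit, on the Grassmannian, of integrands $F_1+c\area$ such that $c>0$ and $F_1$ is smooth, convex if $F_0$ is, and $g$-semi-elliptic for every $g$ for which $F_0$ is.
\end{lemma}

\begin{proof}
Average the rotations of $F_0$ against a smooth probability density on $\mathbf{SO}(n)$ concentrated near the identity. Obtain $F_1$ by adding $c\area$ with small $c$.
\end{proof}

\section{Raising the dimension and non-existence of minimisers}

All our examples will first be built for $2$-planes. In this section we transfer them to higher dimensions. The transfer is arranged so that a minimiser would have to be tangent to the added directions, and this excludes its existence.

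\begin{setup}\label{set:lift}
Write $\R^n=\R^{n_0}\times\R^{m-2}\times\R^{l}$, where $l\ge0$, and let $v$ be the unit $(m-2)$-vector of the middle factor. Let $L:\bigwedge_m\R^n\to\bigwedge_2\R^{n_0}$ be the adjoint of $P\mapsto P\wedge v$. It is a contraction followed by a projection, so it takes simple vectors to simple vectors. We have $|LP|\le|P|$, with equality if and only if $P=LP\wedge v$.

Let $F_*$ be an integrand on $2$-planes in $\R^{n_0}$. An integrand $F$ on $m$-planes in $\R^n$ is called a \emph{lift} of $F_*$ if $F(P)\ge F_*(LP)$ for all $P$, with equality exactly when $|LP|=|P|$.
\end{setup}

\begin{lemma}\label{lem:lift}
In the situation of~\ref{set:lift} the following holds.
\begin{enumerate}
\item\label{i:l:a} $\mu(F_*\circ L,T,g)\ge\mu(F_*,LT,g)$ for every $m$-plane $T$.
\item\label{i:l:b} If $F$ is a lift of $F_*$, then $\mu(F,T_0\wedge v,g)\le\mu(F_*,T_0,g)$ for every $2$-plane $T_0$ in $\R^{n_0}$.
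\item\label{i:l:c} If $F_*=F_1+c\area$ with $F_1$ smooth and $c>0$, then $F_*$ has a smooth lift $F$ such that $F-c\area$ is convex if $F_1$ is, and $g$-semi-elliptic whenever $F_1$ is.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Proof of~\ref{i:l:a}.} We may assume $LT\ne0$. Slice a test pair $(C,Q)$ parallel to $T$ by the middle coordinate $t\in\R^{m-2}$ and project the slices to $\R^{n_0}$. For almost all $t$ at which the slice of $Q$ is non-empty we get a test pair $(C_t,Q_t)$ parallel to $LT$. The co-area and area formulas give
\[
 \Phi_{F_*\circ L}(\spt C)\ge\int\Phi_{F_*}(\spt C_t)\,dt,\qquad \int\HM^2(Q_t)\,dt=|LT|\,\HM^m(Q).
\]

\emph{Proof of~\ref{i:l:b}.} This is clear if $m=2$. Otherwise, let $(C,Q)$ be a test pair parallel to $T_0$, write $C-gQ=\partial W$, and let $K=[0,h]^{m-2}$. Then $(C\times K-W\times\partial K,\ Q\times K)$ is a test pair. Its energy is at most $h^{m-2}\Phi_{F_*}(\spt C)+O(h^{m-3})$. Let $h\to\infty$.

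\emph{Proof of~\ref{i:l:c}.} Choose $M:[0,\infty)^2\to\R$ convex, positively homogeneous, non-decreasing in each variable, smooth away from $0$, and equal to the larger variable whenever that is at least twice the smaller one. Then $M$ dominates both variables and is a supremum of linear forms with non-negative coefficients. Choose $b>0$ with $F_1\ge2b\area$ and set
\[
 F(P)=M\bigl(F_1(LP),b|P|\bigr)+c|P| .
\]
Near the planes with $LP=0$ this equals $(b+c)|P|$, so $F$ is smooth. We have $F(P)\ge F_1(LP)+c|P|$, with equality if $|LP|=|P|$, so $F$ is a lift. The remaining claims follow from~\ref{i:l:a}, \ref{lem:value}, and~\ref{rem:degree}.
\end{proof}

\begin{lemma}\label{lem:nonexist}
Let $F$ be a smooth lift of $F_*$ and assume $\mu(F_*,T_0,g)<F_*(T_0)$. Let $D$ be the unit disc of $T=T_0\wedge v$. Then $F$ is not $g$-semi-elliptic and $\Phi_{w_TF}$ has no minimiser among the surfaces spanning $g[\partial D]$.
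\end{lemma}

\begin{proof}
We have $w_T\ge1$, with equality on $T$. By~\ref{lem:value} and~\ref{lem:lift} the three functionals $\Phi_{w_TF}\ge\Phi_F\ge\Phi_{F_*\circ L}$ have the same infimum, namely
\[
 \mu(F_*,T_0,g)\HM^m(D)<\Phi_F(D).
\]
This proves the first claim. If $S$ were a minimiser, all three functionals would agree on $S$. We show that then $\HM^m(D\without S)=0$, which is a contradiction.

If $m=2$, then $\HM^2(S\without T)=0$ because $w_T>1$ off $T$. The orthogonal projection of $S$ onto $T$ covers $D$, since otherwise $S$ could be retracted onto $\partial D$. The claim follows.

If $m\ge3$, then almost all tangent planes of $S$ contain the middle factor. Use coordinates $(x,t,z)\in\R^{m-1}\times\R\times\R^{n-m}$ in which $T=\{z=0\}$ and the $t$-axis lies in that factor. By the area formula the map $h(x,t,z)=(x,|z|)$ satisfies $\LM^m(h[S])=0$. Suppose $D\not\subseteq S$. Then we can find an interior point $(x_0,t_0,0)$ of $D$ and $r>0$ such that $(x_0,r)\notin h[S]$ and $S$ misses $\{(x_0,t_0)\}\times\mathbf B(0,r)$. Take $t_1$ large and let $d$ be the signed distance to the boundary of the cylinder $[t_0,t_1]\times\mathbf B(0,r)\subseteq\R\times\R^{n-m}$. The map
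\[
 (x,t,z)\mapsto(x-x_0,\,d(t,z))\in\R^m
\]
has no zero on $S\cup\partial D$. On $D$ it has exactly one zero, which is non-degenerate. After normalisation it maps $S\cup\partial D$ to the unit sphere with degree $\pm1$ on $\partial D$. Thus $S$ does not span $g[\partial D]$.
\end{proof}

\section{Two examples in $\R^4$}

Here $m=2$ and $\R^4=\C\times\C$. Let $X$ and $Y$ be the projections onto the two factors and put $\xi=J_X$, $\zeta=J_Y$. The first example is a Lagrangian M\"obius band (cf.~\cite{Qiu01,Gol04}) whose core is filled with a disc. As an integral chain this disc would have multiplicity two, but as a set it is counted once.

\begin{lemma}\label{lem:mobius}
Let $F_*=(\area^2+49(\xi+\zeta)^2)^{1/2}$ and $T_0=\C\times\{0\}$. Then $\mu(F_*,T_0,g)<F_*(T_0)$ for every $G$ and $g$.
\end{lemma}

\begin{proof}
Let $D$ be the unit disc of $T_0$, $D'=\{0\}\times\mathbf B(0,2^{-1/2})$, and
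\[
 M=\bigl\{(\cos s\,e^{i\theta},\,2^{-1/2}\sin s\,e^{2i\theta}):0\le s\le\pi/2,\ \theta\in\R\bigr\}.
\]
In polar coordinates with radii $r_1,r_2$ the form $\xi+\zeta$ restricts on $M$ to $\frac12d(r_1^2+2r_2^2)\wedge d\theta=0$. The area element of $M$ is $2^{-1/2}(1+\sin^2s)\,ds\,d\theta$. The circle $\partial D$ is contractible in $M\cup D'$, so this surface spans $g[\partial D]$. Since $\pi<10/3$,
\[
 \Phi_{F_*}(M\cup D')=\tfrac34\sqrt2\,\pi^2+\tfrac52\sqrt2\,\pi<5\sqrt2\,\pi=\Phi_{F_*}(D).
\]
Now apply~\ref{lem:value}.
\end{proof}

The second example shows the counting argument in its simplest form. One projection determines the coefficients, and the other one adds them up.

\begin{lemma}\label{lem:threshold}
Let $k\ge2$ be an integer, $a=2k^2$, and
\[
 F_0=\max\bigl\{a|\xi|+|\zeta|,\ \tfrac a2|\xi|+k|\zeta|,\ |a\xi+k\zeta|\bigr\}.
\]
\begin{enumerate}
\item\label{i:t:a} If the order of $g$ is greater than $k$ or infinite, then $F_0$ is $g$-semi-elliptic.
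\item\label{i:t:b} Let $D=\{(z,z):|z|\le1\}$. For each $j\in\{2,\dots,k\}$ there is a surface $S_j$ with $\Phi_{F_0}(S_j)<\Phi_{F_0}(D)$ which spans $g[\partial D]$ whenever $jg=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Proof of~\ref{i:t:a}.} Let $(C,Q)$ be a test pair parallel to $T$. If $\xi(T)\zeta(T)\le0$, then the maximum at $T$ is attained by one of the first two entries, and~\ref{rem:degree} applies. So assume $\xi(T)>0$ and $\zeta(T)>0$.

Let $S'$ consist of the points of $\spt C$ which are alone in a fibre of $X$ satisfying \eqref{eq:degree}, and let $S''=\spt C\without S'$. Then $\theta_X=g$ on $S'$ and
\[
 \LM^2(X[Q])\le\Phi_{|\xi|}(S')+\tfrac12\Phi_{|\xi|}(S'').
\]
Split $S'$ into $S^+$, where $\xi\zeta\ge0$, and $S^-$, where $\xi\zeta<0$. On $S^-$ we have $\theta_Y=-g$. If a typical fibre of $Y$ over $Y[Q]$ consists of $i$ points, all in $S^-$, then $(i+1)g=0$ by \eqref{eq:degree}, so $i\ge k$. Therefore
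\[
 k\LM^2(Y[Q])\le k\Phi_{|\zeta|}(S^+\cup S'')+\Phi_{|\zeta|}(S^-).
\]
Use the three entries of $F_0$ on $S^-$, $S''$, and $S^+$ respectively. We obtain
\[
 \Phi_{F_0}(\spt C)\ge a\LM^2(X[Q])+k\LM^2(Y[Q])=\Phi_{F_0}(Q).
\]

\emph{Proof of~\ref{i:t:b}.} Let $S_j$ be the union of the torus $\{|z_1|=|z_2|=1\}$ and the graph of the map $re^{i\theta}\mapsto re^{-i(j-1)\theta}$ over the unit disc. On the torus $\partial D$ has class $(1,1)$ and the boundary of the graph has class $(1,1-j)$. Hence, $S_j$ spans $g[\partial D]$ if $jg=0$. Both $\xi$ and $\zeta$ vanish on the torus, and the map has Jacobian $1-j$. Thus
\[
 \Phi_{F_0}(S_j)=\pi(a+j-1)<\pi(a+k)=\Phi_{F_0}(D).\qedhere
\]
\end{proof}

\section{Lipschitz approximation and non-convex elliptic integrands}

If a projection is almost injective on a competitor, then most of the competitor lies on a Lipschitz graph. We prove this by the maximal function method, known from Acerbi and Fusco~\cite{AF84} for maps and from De~Lellis and Spadaro~\cite{DS14} for currents. For us it is essential that the constants do not depend on $G$ and that only slopes above a given threshold contribute to the error.

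\begin{setup}\label{set:excess}
Let $(C,Q)$ be a test pair with $Q\subseteq T$. Let $\widehat S$ be the support of the locally finite chain $C+g(T-Q)$. It coincides with $T$ outside a bounded set. For an integrand $F$ and any large ball $B$ put
\[
 \EE(F)=\Phi_F(\widehat S\cap B)-\Phi_F(T\cap B).
\]
Then $\Phi_F(\spt C)-\Phi_F(Q)\ge\EE(F)$. Let $X:\R^n\to\R^m$ be linear with $J_X(T)>0$ and let $n_X(y)$ be the number of points of $\widehat S\cap X^{-1}\{y\}$. As in \eqref{eq:degree}, the coefficients $\theta_X$ add up to $g$ on almost every fibre. Hence, $n_X\ge1$ almost everywhere and
\[
 \EE(|J_X|)=\int(n_X-1)\,d\LM^m\ge0 .
\]
For a linear function $u:\R^n\to\R$ we define the integrand
\[
 N_{X,u}(P)=\Bigl(\sum_{i=1}^m\langle P,X^1\wedge\dots\wedge X^{i-1}\wedge u\wedge X^{i+1}\wedge\dots\wedge X^m\rangle^2\Bigr)^{1/2}.
\]
\end{setup}

\begin{lemma}\label{lem:lip}
In the situation of~\ref{set:excess} let $\lambda>0$ and $N_{X,u}(T)\le\lambda J_X(T)$. There exist $\Gamma=\Gamma(m)$ and a bounded Borel set $Z\subseteq\R^m$ such that
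\begin{enumerate}
\item $\LM^m(Z)\le\Gamma\EE(|J_X|)+\Gamma\lambda^{-1}\int_{\widehat S}(N_{X,u}-\lambda|J_X|)_+\,d\HM^m$;
\item over each $y\notin Z$ lies exactly one point $x\in\widehat S$, and $\theta_X(x)=g$;
\item $|u(x-x')|\le\Gamma\lambda|X(x-x')|$ for $x,x'\in\widehat S\without X^{-1}[Z]$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $q=(X,u):\R^n\to\R^m\times\R$. The cycle $q_\#(C-gQ)$ bounds a polyhedral $(m+1)$-chain. Add to this chain $g$ times the suitably oriented half-space below $q[T]$. The boundary of the sum is supported in $q[\widehat S]$, so its coefficient is locally constant off $q[\widehat S]$. Let $U$ be the open set where this coefficient is non-zero. Outside a bounded set $U$ is the half-space below $q[T]$. Define
\[
 f(y)=\int_{\R}\bigl(\mathbf 1_U(y,t)-\mathbf 1_{(-\infty,0)}(t)\bigr)\,dt .
\]
If $x$ is the only point of $\widehat S$ over $y$, then $f(y)=u(x)$. Let $\nu'$ be the component in $\R^m$ of the unit normal of the polyhedron $q[\widehat S]$. The divergence theorem and the area formula show that $f$ has locally bounded variation and that for Borel sets $A$
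\[
 |Df|(A)\le\int_{q[\widehat S]\cap(A\times\R)}|\nu'|\,d\HM^m\le\int_{\widehat S\cap X^{-1}[A]}N_{X,u}\,d\HM^m\le\lambda\LM^m(A)+\beta(A),
\]
where
\[
 \beta(A)=\lambda\int_A(n_X-1)\,d\LM^m+\int_{\widehat S\cap X^{-1}[A]}(N_{X,u}-\lambda|J_X|)_+\,d\HM^m .
\]
The measure $\beta$ is finite and compactly supported. Let $Z$ consist of the points where $n_X\ne1$ or the maximal function of $\beta$ exceeds $\lambda$. Add to it the bounded null set of points over which the degree formula fails or which are not Lebesgue points of $f$. Then $Z$ is bounded, (b) is clear, and (a) is the weak type estimate. Off $Z$ the maximal function of $|Df|$ is at most $2\lambda$. Hence, $f$ is $\Gamma\lambda$-Lipschitz there by the Poincar\'e inequality; see~\cite[6.6.2]{EG92}. This is (c).
\end{proof}

For $A\in\operatorname{Hom}(\R^m,\R^{n-m})$ set $P_A=(e_1+Ae_1)\wedge\dots\wedge(e_m+Ae_m)$. Recall that a continuous real function $f$ of $A$ is \emph{quasiconvex} if $\int(f(Du)-f(A))\,d\LM^m\ge0$ for all $A$ and all Lipschitz maps $u$ equal to $A$ outside a bounded set.

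\begin{theorem}\label{thm:extension}
Let $f$ be quasiconvex and let $\mathcal A$ be a bounded set of matrices. There exist $c\in\R$ and an integrand $F$, which is $g$-semi-elliptic for all $G$ and $g$, such that $F(P_A)=f(A)+c$ for $A\in\mathcal A$.
\end{theorem}

\begin{proof}
Replacing $f$ by the quasiconvex function $(f-\inf_{\mathcal A}f)_+$, we may assume $f\ge0$. Let $X$ be the projection onto $\R^m$ and $J=|J_X|$. Choose $R\ge1$ with $|P_A|\le R$ on $\mathcal A$ and put $M=\max\{f(A):|P_A|\le4R\}$. Define the integrand $f_0$ by $f_0(P_A)=\min\{f(A),M\}$, and by $f_0=0$ where $J=0$. For $\Lambda\ge\max\{M,1\}$ set
\[
 F=\Lambda J+\max\{f_0+\Lambda RJ,\ \Lambda\area\}.
\]
Then $F(P_A)=f(A)+\Lambda(1+R)$ on $\mathcal A$. Note that $f_0+\Lambda RJ\le2\Lambda RJ$.

Consider a test pair as in~\ref{set:excess}. If the maximum at $T$ is attained by the second entry, we use~\ref{rem:degree}. Otherwise $T$ is the graph of some $A_0$ with $|P_{A_0}|\le2R$. Call a point of $\widehat S$ \emph{steep} if its tangent plane satisfies $|P|>4RJ(P)$. Let $s$ be the measure of the steep set and $e=\EE(J)$. At steep points the second entry exceeds the first by at least $\Lambda/2$, so
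\[
 \EE(F)\ge\Lambda e+\EE(f_0)+\Lambda s/2 .
\]
Apply~\ref{lem:lip} with $\lambda=4R$ to each of the last $n-m$ coordinates, noting that $N_{X,u}\le\area$ for them. Let $Z$ be the union of the exceptional sets and of the projection of the steep set. Then $\LM^m(Z)\le\Gamma(e+s)$, where $\Gamma=\Gamma(n)$. Over $\R^m\without Z$ the set $\widehat S$ is the graph of a $\Gamma R$-Lipschitz map, which we extend to a $\Gamma R$-Lipschitz map $u$ on $\R^m$. It equals $A_0$ outside a bounded set. Over almost every $y\notin Z$ the tangent plane of $\widehat S$ is the graph of $Du(y)$ and is not steep. With $M'=\max\{f(A):\|A\|\le\Gamma R\}$, quasiconvexity gives
\[
 \EE(f_0)\ge\int(f(Du)-f(A_0))\,d\LM^m-M'\LM^m(Z)\ge-M'\Gamma(e+s).
\]
Neither $M'$ nor $\Gamma$ depends on $\Lambda$. Thus $\EE(F)\ge0$ once $\Lambda\ge2M'\Gamma$.
\end{proof}

\begin{proof}[Proof of~\ref{thm:convex}]
The integrand in~\ref{i:cv:a} comes from a scalar product. Its Hessian is positive definite transversally to rays, so it is uniformly convex. It is a lift of the integrand of~\ref{lem:mobius}, and~\ref{lem:nonexist} applies.

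For~\ref{i:cv:b} take a quasiconvex function $f$ of $2\times2$ matrices which is not polyconvex; see Alibert and Dacorogna~\cite{AD92}. The coordinates of $P_A$ are, up to sign, $1$ and the minors of $A$. So there are matrices $A_0,\dots,A_l$ and numbers $t_i\ge0$ with $\sum_{i=1}^lt_i=1$, $P_{A_0}=\sum t_iP_{A_i}$, and $f(A_0)>\sum t_if(A_i)$. Apply~\ref{thm:extension} in $\R^4$ with $\mathcal A=\{A_0,\dots,A_l\}$, then~\ref{lem:smooth}, and then~\ref{lem:lift}\ref{i:l:c}. We obtain a smooth $F$, elliptic with respect to every group, such that
\[
 F(P_{A_0}\wedge v)>\sum t_iF(P_{A_i}\wedge v).
\]
It is not convex, and it is elliptic by~\ref{rem:hopf}.
\end{proof}

\section{Prescribing the set of primes}

The integrand of~\ref{lem:threshold} detects only the size of the order of $g$, because a competitor is free to choose how many sheets it stacks. To detect divisibility we must force this number. We use $k+1$ kinds of sheets, each watched by its own projection $X_j$, and a projection $Y$ which sees all of them. Auxiliary projections will show that $Y$ is a small Lipschitz perturbation of $X_j$ on the sheets of kind $j$. Consequently, a typical fibre of $Y$ meets either all kinds or none.

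Fix an integer $k\ge2$. We begin with the model competitor.

\begin{setup}\label{set:complex}
Let $\Sigma\subseteq\C$ be a regular hexagon of side $1$, with boundary parameterised counterclockwise by arc length $s\in\R/6\Z$. Let $K$ be obtained from $\Sigma$ by identifying $s$ with $s+6/k$. For an integer $r\ge0$ triangulate $\Sigma$ by equilateral triangles of side $2^{-r}/k$. Choose distinct points $z_*,z_0,\dots,z_k$ among the centroids of the triangles for $r=0$. They remain centroids for every $r$.

Call a circle valued map \emph{standard at $z_j$} if it equals $(z-z_j)/|z-z_j|$ near $z_j$. Call it \emph{standard at $z_*$} if it equals the complex conjugate of $(z-z_*)/|z-z_*|$ near $z_*$. These local degrees add up to $k$. Hence, there is a continuous map
\[
 \varphi:K\without\{z_*,z_0,\dots,z_k\}\to\mathbf S^1
\]
which is standard at all these points and equals $e^{2\pi iks/6}$ on $\partial\Sigma$.

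For each $j\in\{0,\dots,k\}$ choose continuous maps $\varphi_j,\varphi_j',\varphi_j'':K\without\{z_*,z_j\}\to\mathbf S^1$ which are standard at $z_*$ and $z_j$ and equal $1$ near $\partial\Sigma$. The two degrees cancel, so such a map can be made equal to $1$ outside any neighbourhood of an arc from $z_*$ to $z_j$. Choose $\varphi_j$ first and let $U_j$ be an open neighbourhood of $\{z_*,z_j\}$ on which $\varphi_j=\varphi$. Using two arcs which meet only at their ends, we arrange that
\begin{equation}\label{eq:corridors}
 \text{the closures of }\{\varphi_j'\ne1\}\text{ and }\{\varphi_j''\ne1\}\text{ meet only inside }U_j .
\end{equation}

Let $V\subseteq K$ be the set of vertices. Two vertices are \emph{adjacent} if an edge joins them. A subset of $V$ is \emph{small} if any two of its points are joined by a path of at most two edges. Our ambient space is the hyperplane $\{x\in\R^V:\sum x_v=0\}$, which we identify with $\R^{n_0}$.

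Divide $\mathbf S^1$ into three congruent half-open arcs and label them by the vertices of a triangle $\Delta\subseteq\R^2$. Each of the above maps then assigns a vertex of $\Delta$, its \emph{colour}, to every $v\in V$. It thereby defines a linear map $\R^V\to\R^2$ which sends $e_v$ to the colour of $v$. Denote the linear maps so obtained from $\varphi,\varphi_j,\varphi_j',\varphi_j''$ by $Y,X_j,X_j',X_j''$, and set
\[
 \XX_j=\{X_j,X_j',X_j''\},\qquad \XX=\XX_0\cup\dots\cup\XX_k .
\]
We call a map \emph{degenerate} on $A\subseteq V$ if it uses at most two colours there.
\end{setup}

\begin{lemma}\label{lem:colours}
For all large $r$ the following holds.
\begin{enumerate}
\item\label{i:c:a} On each small set either all maps of $\XX$ agree with $Y$; or, for some $j$, the maps of $\XX_j$ agree with $Y$ and the other maps of $\XX$ are degenerate; or $Y$ and all maps of $\XX$ are degenerate.
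\item\label{i:c:b} A map of $\XX_j$ is non-degenerate exactly on the triangles centred at $z_*$ and $z_j$. The map $Y$ is non-degenerate exactly on those centred at $z_*,z_0,\dots,z_k$.
\item\label{i:c:c} If $Ye_v\ne X_je_v$, then $X_j'$ or $X_j''$ gives one colour to $v$ and all vertices adjacent to it.
\end{enumerate}
\end{lemma}

\begin{proof}
The diameters in $K$ of small sets tend to zero as $r\to\infty$. By uniform continuity each map is degenerate on the small sets outside a fixed neighbourhood of its singular points. Near a singular point all maps which are singular there agree. This gives~\ref{i:c:a}.

The vertices of the triangle centred at a singular point are seen from that point at mutual angles $2\pi/3$, so they get three colours. Every other triangle subtends an angle of at most $2\pi/3$, and a closed arc of that length cannot meet all three half-open arcs. This gives~\ref{i:c:b}.

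If $Ye_v\ne X_je_v$, then $v\notin U_j$. By \eqref{eq:corridors} and compactness, each point of $K\without U_j$ is at a definite distance from one of the two closures. This gives~\ref{i:c:c}.
\end{proof}

\begin{setup}
Fix such an $r$ and define
\[
 H=\sum_{X\in\XX}|J_X|,\qquad \omega=\sum_{j=0}^kJ_{X_j}-J_Y,\qquad
 N(P)=\sum_{v,v'\text{ not adjacent}}|\langle P,x_v\wedge x_{v'}\rangle| .
\]
Let $\ZZ$ be the set of oriented $2$-planes in $\R^{n_0}$ on which $N$ vanishes. We say that $P\in\ZZ$ has \emph{type $*$} if $J_X(P)=J_Y(P)$ for all $X\in\XX$. It has \emph{type $j$} if $J_X(P)=J_Y(P)$ for $X\in\XX_j$ and $J_X(P)=0$ for the other $X\in\XX$. Note that $\omega=kJ_Y$ on planes of type $*$ and $\omega=0$ on planes of type $j$.
\end{setup}

\begin{lemma}\label{lem:types}
\begin{enumerate}
\item\label{i:ty:a} Every $P\in\ZZ$ has one of the types $*,0,\dots,k$.
\item\label{i:ty:b} If $Ye_v\ne X_je_v$, then $N_{X,x_v}\le\Gamma N$ for some $X\in\XX_j$.
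\end{enumerate}
\end{lemma}

\begin{proof}
Let $A$ be the set of those $v$ for which $x_v$ does not vanish on the plane $P$. The restrictions of the $x_v$ span the dual of $P$. If two of them are not proportional, the vertices are adjacent, because $N(P)=0$. If two non-zero ones are proportional, both are independent of a third. So $A$ is small. On $P$ we have $X=\sum_{v\in A}x_vXe_v$ and $\sum_{v\in A}x_v=0$. Hence, $J_X(P)=0$ if $X$ is degenerate on $A$, and~\ref{i:ty:a} follows from~\ref{lem:colours}\ref{i:c:a}.

For~\ref{i:ty:b} take $X$ from~\ref{lem:colours}\ref{i:c:c}. On $\R^{n_0}$ we have $X=\sum_{v'}x_{v'}(Xe_{v'}-Xe_v)$, and only vertices not adjacent to $v$ contribute.
\end{proof}

\begin{setup}\label{set:model}
Fix a vertex $v_0$ and map $K$ to $\R^{n_0}$ by $v\mapsto e_v-e_{v_0}$, affinely on each triangle. Let $Q_0$ be the image of the triangle centred at $z_*$ and let $R$ be the union of the images of all other triangles. Since $\partial\Sigma$ runs $k$ times around a closed polygon $\gamma$, the set $R$ carries an integral chain with boundary $\partial Q_0-k\gamma$. If $kg=0$, then $g$ times this chain forms a test pair with $Q_0$.

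The integrand $N$ vanishes on all these triangles, and~\ref{lem:colours} gives
\[
 \Phi_H(R)=\Phi_H(Q_0),\qquad \Phi_{|\omega|}(R)=0,\qquad \Phi_{|\omega|}(Q_0)=k\LM^2(\Delta).
\]
Fix $\delta>0$ with $\delta\HM^2(R)<k\LM^2(\Delta)$. For $a,\Lambda>0$ define the convex integrand
\[
 F_0=aH+\max\{|\omega|,\ \delta\area,\ \Lambda N\}.
\]
For all $a$ and $\Lambda$ we have
\begin{equation}\label{eq:beats}
 \Phi_{F_0}(R)<\Phi_{F_0}(Q_0).
\end{equation}
\end{setup}

\begin{theorem}\label{thm:rigid}
There exist $a,\Lambda>0$ such that $F_0$ is $g$-semi-elliptic for every $G$ and every $g\in G$ with $kg\ne0$.
\end{theorem}

\begin{proof}
In this proof $\Gamma$ depends only on the objects fixed above, including $\delta$. It does not depend on $a$, $\Lambda$, $G$, $g$, the test pair, or the small number $\eta>0$ chosen at the end.

Call a plane $P$ \emph{bad} if $\dist(P,\ZZ)>\eta$. A plane which is not bad is called \emph{flat} if $|\omega(P)|\ge\delta/2$ and \emph{steep} otherwise. Points of a surface are named after their tangent planes. By compactness $N\ge\nu$ on bad planes for some $\nu=\nu(\eta)>0$. On all other planes $N\le\Gamma\eta$. For small $\eta$ a flat plane is $\eta$-close to a plane of type $*$. Therefore,
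\begin{equation}\label{eq:flat}
 \text{on a flat plane $\omega$, $J_Y$, and all $J_X$ with $X\in\XX$ have one sign and modulus at least $\tfrac{\delta}{4k}$.}
\end{equation}

Consider a test pair as in~\ref{set:excess}. If the maximum in $F_0(T)$ is attained by the second or third entry, we use~\ref{rem:degree}. Otherwise $|\omega(T)|>\max\{\delta,\Lambda N(T)\}$. Then $T$ is flat, provided $\Lambda\nu\ge\sup|\omega|$. Reversing both $C$ and $Q$ if necessary, we assume $\omega(T)>0$. Let $b$ and $s$ be the measures of the bad and the steep part of $\widehat S$, and let $e=\EE(H)$. Then
\begin{equation}\label{eq:budget}
 \EE(F_0)\ge ae+\EE(|\omega|)+(\Lambda\nu-\Gamma)b+\delta s/2 .
\end{equation}
We shall prove that for small $\eta$
\begin{equation}\label{eq:goal}
 \EE(|\omega|)\ge-\Gamma\varepsilon,\qquad\text{where}\quad\varepsilon=\eta^{-1/2}(e+b)+\eta^{1/4}s .
\end{equation}
This suffices: choose first $\eta$ with $\Gamma\eta^{1/4}\le\delta/2$, and then $a$ and $\Lambda$ so large that the right side of \eqref{eq:budget} is non-negative.

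\emph{Step 1: sorting the sheets.} Suppose the tangent plane $P$ at $x\in\widehat S$ is not bad and $|J_Y(P)|\ge\eta^{1/4}$. Then $J_Y\ne0$ at a nearest point of $\ZZ$, so that point has exactly one type by~\ref{lem:types}\ref{i:ty:a}. According to this type we put $x$ into one of the disjoint sets $S_*,S_0,\dots,S_k$. Let $S'$ be the rest of $\widehat S$. By \eqref{eq:flat} all flat points lie in $S_*$. Moreover,
\begin{equation}\label{eq:ratio}
 \tfrac12\le J_X/J_Y\le2\quad\text{on }S_*\cup S_j\text{ for }X\in\XX_j .
\end{equation}
Almost every point outside $S_*\cup S_j$ is either bad, or steep with $|J_{X_j}|\le\Gamma\eta^{1/4}$. Almost every point of $S'$ is either bad, or steep with $|J_Y|<\eta^{1/4}$. Hence,
\begin{equation}\label{eq:rest}
 \Phi_{|J_Y|}(S')+\Phi_{|J_{X_j}|}\bigl(\widehat S\without(S_*\cup S_j)\bigr)\le\Gamma\varepsilon .
\end{equation}

\emph{Step 2: $Y$ is almost a bijection on $S_*\cup S_j$.} Fix $j$. Apply~\ref{lem:lip} to the following triples $(X,u,\lambda)$:
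\begin{itemize}
\item $(X_j,x_v,\eta^{-1/4})$ for every $v\in V$;
\item $(X,x_v,\eta^{1/2})$ for every $v$ with $Ye_v\ne X_je_v$, where $X\in\XX_j$ is given by~\ref{lem:types}\ref{i:ty:b}.
\end{itemize}
For small $\eta$, \eqref{eq:flat} shows in both cases that $N_{X,u}\le\lambda|J_X|$ on flat planes, and in particular on $T$. The term $\lambda^{-1}\int(N_{X,u}-\lambda|J_X|)_+$ is at most $\Gamma\eta^{1/4}(s+b)$ in the first case, and at most $\Gamma(\eta^{1/2}s+\eta^{-1/2}b)$ in the second. So each exceptional set $Z$ satisfies
\[
 \Phi_{|J_X|}(\widehat S\cap X^{-1}[Z])=\int_Zn_X\,d\LM^2\le\LM^2(Z)+e\le\Gamma\varepsilon .
\]
Let $W_j$ be $S_*\cup S_j$ with all these sets $X^{-1}[Z]$ removed. By \eqref{eq:ratio} and \eqref{eq:rest},
\begin{equation}\label{eq:good}
 \Phi_{|J_Y|}\bigl((S_*\cup S_j)\without W_j\bigr)+\Phi_{|J_{X_j}|}(\widehat S\without W_j)\le\Gamma\varepsilon .
\end{equation}
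By~\ref{lem:lip} and \eqref{eq:ratio} the map $X_j$ is injective on $W_j$, and $\theta_Y=\theta_{X_j}=g$ there.

Let $x,x'\in W_j$. The first family of triples gives $|x-x'|\le\Gamma\eta^{-1/4}|X_j(x-x')|$. The second gives $|x_v-x_v'|\le\Gamma\eta^{1/2}|x-x'|$ whenever $Ye_v\ne X_je_v$. Thus, for small $\eta$,
\[
 |(Y-X_j)(x-x')|\le\Gamma\eta^{1/4}|X_j(x-x')|\le\tfrac12|X_j(x-x')| .
\]
By Kirszbraun's theorem there is $h_j:\R^2\to\R^2$ with $\Lip(h_j-\mathrm{id})\le\frac12$ and $Y=h_j\circ X_j$ on $W_j$. Such a map is a homeomorphism onto $\R^2$, and both $h_j$ and $h_j^{-1}$ are $2$-Lipschitz. Since $X_j[\widehat S]$ has full measure, \eqref{eq:good} yields
\begin{equation}\label{eq:onto}
 \LM^2(\R^2\without Y[W_j])\le4\LM^2(\R^2\without X_j[W_j])\le\Gamma\varepsilon .
\end{equation}

\emph{Step 3: counting.} By \eqref{eq:rest}, \eqref{eq:good}, and \eqref{eq:onto}, for all $y$ outside a set of measure $\Gamma\varepsilon$ the fibre $\widehat S\cap Y^{-1}\{y\}$ has the following properties. It satisfies the degree formula. It misses $S'$ and all the sets $(S_*\cup S_j)\without W_j$. It meets every $W_j$, necessarily in exactly one point.

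If such a fibre has no point of $S_*$, then it consists of exactly $k+1$ points, one in each $S_j$. All of them have $\theta_Y=g$, so $(k+1)g=g$. This contradicts $kg\ne0$. Hence, the fibre has a point of $S_*$, and this point belongs to $W=W_0\cap\dots\cap W_k$. Using $h_j^{-1}$ we conclude that
\begin{equation}\label{eq:W}
 \LM^2(\R^2\without X_j[W])\le4\LM^2(\R^2\without Y[W])\le\Gamma\varepsilon\quad\text{for }j=0,\dots,k .
\end{equation}

\emph{Step 4: the energy.} The set $W$ coincides with $T$ outside a large ball $B$. Each $X\in\{X_0,\dots,X_k,Y\}$ is injective on $W$ and maps $T$ bijectively onto $\R^2$. Therefore
\[
 \Phi_{|J_X|}(W\cap B)-\Phi_{|J_X|}(T\cap B)=-\LM^2(\R^2\without X[W]).
\]
By \eqref{eq:ratio} we have $|\omega|\ge\sum_j|J_{X_j}|-|J_Y|$ on $W$, and by \eqref{eq:flat} equality holds on $T$. Together with \eqref{eq:W} this gives
\[
 \EE(|\omega|)\ge\LM^2(\R^2\without Y[W])-\sum_{j=0}^k\LM^2(\R^2\without X_j[W])\ge-\Gamma\varepsilon ,
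\]
which is \eqref{eq:goal}.
\end{proof}

It remains to assemble the pieces.

\begin{proof}[Proof of~\ref{thm:main}]
If $\Pi$ is empty, take the area integrand. Otherwise let $k$ be the product of the primes in $\Pi$. Let $F_0$ be the integrand on $\R^{n_0}$ given by~\ref{thm:rigid}, and let $T_0$ be the plane parallel to $Q_0$. By~\ref{lem:smooth} choose $F_*=F_1+c\area$ so close to $F_0$ that \eqref{eq:beats} persists. For $n\ge n_0+m-2$ let $F$ be the lift from~\ref{lem:lift}\ref{i:l:c} and let $T=T_0\wedge v$. Then $F$ is smooth and uniformly convex, and $F-c\area$ is $g$-semi-elliptic whenever $kg\ne0$.

If $G$ has no element whose order belongs to $\Pi$, then $kg\ne0$ for all $g\ne0$, so $F$ is elliptic with respect to $G$. Together with~\ref{thm:almgren} this also proves~\ref{i:m:b}. If the order of $g$ belongs to $\Pi$, then $\mu(F_*,T_0,g)<F_*(T_0)$ by~\ref{set:model}. Now~\ref{lem:nonexist} completes the proof of~\ref{i:m:a} and proves~\ref{i:m:c}.

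Finally, let $\Pi$ be the set of all primes not exceeding some $k\ge2$. A group has no element with order in $\Pi$ if and only if it has no non-zero element of order at most $k$. So we can repeat the argument with $n_0=4$ and with $F_0$ from~\ref{lem:threshold}, preserving the finitely many strict inequalities of~\ref{lem:threshold}\ref{i:t:b}.
\end{proof}

\section{Consequences for the atomic condition}\label{sec:ac}

The atomic condition~\cite[Definition 1.1]{DDG18} characterises the positive integrands of class $\mathscr C^1$ for which Allard's rectifiability theorem holds. We need only two of its consequences. If $F$ satisfies it, then
\begin{itemize}
\item $F$ is convex; see~\cite[Theorem 1.16]{DLY25};
\item $\Phi_F(S)>\Phi_F(D)$ whenever $D$ is a disc, $S$ is a surface which cannot be retracted onto $\partial D$, and $\HM^m(S)>\HM^m(D)$; see~\cite[Theorem 8.8]{DK20}.
\end{itemize}

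\begin{corollary}
Let $2\le m\le n-2$. The atomic condition fails for some smooth elliptic integrand. It also fails for some integrand induced by a scalar product on $\bigwedge_m\R^n$.
\end{corollary}

\begin{proof}
The integrand of~\ref{thm:convex}\ref{i:cv:b} violates the first property. For the integrand of~\ref{thm:convex}\ref{i:cv:a} there is a surface $S$ spanning $[\partial D]$ with $\Phi_F(S)<\Phi_F(D)$. We have $\HM^m(S)\ge\HM^m(D)$, and adding a tiny distant disc to $S$ makes this strict. So the second property is violated.
\end{proof}

\begin{remark}
For $n-m\ge3$ the second statement is due to~\cite{JKL26}, where already the rank part of the atomic condition fails. In co-dimension two we make no claim about the rank part alone.
\end{remark}

\end{document}
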